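\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\aL}{\underline{L}^2}
\newcommand{\Lp}{L^p(\mathbb{P})}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Spectral shape optimization in periodic and random media]{Spectral shape optimization in periodic and random media: convergence rates and fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize a monotone function of the first $k$ Dirichlet eigenvalues of $-\nabla\cdot(a(x/\ep)\nabla\cdot)$ over sets of unit volume in a convex container. The coefficients are only measurable and may be periodic or random. We prove that the optimal value, and in particular the optimal $k$-th eigenvalue, converges at a linear rate up to logarithms and has variance $O(\ep^d)$. Both powers are optimal. For the principal eigenvalue we find the limit law of the fluctuations. It is the minimum of a Gaussian field, and the optimal set converges to an ellipsoid centered at the minimum point. No regularity of the free boundary is used. The main tools are a Lipschitz estimate which needs minimality only near the microscopic scale, and a selection principle with a logarithmic barrier.
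\end{abstract}
\maketitle

\section{Introduction}

Let $\lambda_1(U,a)\le\lambda_2(U,a)\le\cdots$ be the Dirichlet eigenvalues of a uniformly elliptic operator $-\nabla\cdot(a(x)\nabla\cdot)$ on a set $U\subset\R^d$, $d\ge2$. The basic problem of spectral shape optimization is
\begin{equation}\label{e.M}
M(a)=\inf\{F(\lambda_1(U,a),\dots,\lambda_k(U,a)):\ U\subset D\text{ quasi-open},\ |U|\le1\}.
\end{equation}
The container $D$ is a bounded convex open set. The cost $F:(0,\infty)^k\to[0,\infty)$ is locally Lipschitz and nondecreasing in each variable, and $F(c,\dots,c,t)\to\infty$ as $t\to\infty$ for each $c>0$. The main examples are $\lambda_k$ and $\lambda_1+\dots+\lambda_k$. For $F=\lambda_1$ and a constant matrix $\bar a$ the problem is solved by the Faber--Krahn inequality. The optimal sets are the translates of the unit volume ellipsoid $E=\bar a^{1/2}B$, with $B$ a ball centered at the origin, as long as one of them fits in $D$.

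We are interested in oscillating coefficients $a_\ep=a(\cdot/\ep)$ with homogenized matrix $\bar a$. Write $M_\ep=M(a_\ep)$ and $M_0=M(\bar a)$. For $F=\lambda_1$, $D=\R^d$ and $a$ periodic and Lipschitz, Feldman \cite{F1} proved that
\[|M_\ep-M_0|\le C\ep|\log\ep|^p\quad\text{for every }p>d+4.\]
His proof shows that certain penalized minimizers inherit a large scale Lipschitz boundary from the ellipsoid. This route is not available for higher eigenvalues. Even for the Laplacian, the optimal sets for $\lambda_k$ with $k\geq 3$ are not explicit, and their regularity theory allows singular points and cusps \cite{KL}. In a random medium there are further questions: how does $M_\ep$ fluctuate, and which of the homogenized optimizers does the medium select?

Our first result covers every problem of the form \eqref{e.M}. The medium is a uniformly elliptic local function of independent variables, see hypotheses (a1) and (a2) in Section \ref{s.notation}. This includes periodic media, random checkerboards and Poisson inclusions. No continuity is assumed.

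\begin{theorem}\label{t.rate}
Assume \textup{(a1)} and \textup{(a2)}. There is $q<\infty$, depending only on the medium, such that for all $p<\infty$ and $\ep\le\frac12$
\[\|M_\ep-M_0\|_{\Lp}\le C\ep|\log\ep|^q\qquad\text{and}\qquad\Var M_\ep\le C\ep^d,\]
where $C$ depends on $F$, $D$, $p$ and the medium. If $a$ is periodic then
\[|M_\ep-M_0|\le C\ep|\log\ep|^{3/2},\]
and this also holds for $D=\R^d$.
\end{theorem}

For the principal eigenvalue we determine the fluctuations exactly. Let $\psi\ge0$ be the $L^2$ normalized principal eigenfunction of $E$ for $\bar a$, extended by zero, and call
\[\Psi=\nabla\psi\otimes\nabla\psi,\qquad X=\{x:\ x+E\subset D\}.\]
In \eqref{e.Q} we associate with the medium a nonnegative bilinear form $\mathcal Q$ on symmetric matrices. Let $G$ be the centered continuous Gaussian field with
\[\E[G(x)G(x')]=\int_{\R^d}\mathcal Q(\Psi(y-x),\Psi(y-x'))\,dy.\]

\begin{theorem}\label{t.law}
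Assume \textup{(a1)} and \textup{(a2)}, let $F=\lambda_1$, and suppose that $X$ has nonempty interior.
\begin{enumerate}[label=\textup{(\roman*)}]
\item As $\ep\to0$, in law and with all moments,
\[\ep^{-d/2}(M_\ep-\E M_\ep)\longrightarrow\min_XG-\E\min_XG.\]
\item If $\mathcal Q\ne0$ then the limit is not Gaussian, and almost surely $G$ has a unique minimum point $x_*$ in $X$. For any measurable choice of optimal sets $U_\ep$, ${\bf 1}_{U_\ep}\to{\bf 1}_{x_*+E}$ in law in $L^1(\R^d)$, jointly with \textup{(i)}.
\item $\mathcal Q\ne0$ for every nonconstant i.i.d.\ checkerboard.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither power of $\ep$ in Theorem \ref{t.rate} can be improved, in any dimension; see Appendix \ref{s.examples}. We do not claim that the logarithms are needed. For $d\ge3$ the fluctuations in Theorem \ref{t.law} live on a much smaller scale than the homogenization error $\ep$, and it is on this smaller scale that the position of the optimizer is decided.
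\end{remark}

\begin{remark}
The convergence rate comes from a deterministic statement, Theorem \ref{t.det}, which applies to any medium with small correctors. Some container is needed in the random case, since a checkerboard on $\R^d$ has arbitrarily large regions of nearly minimal conductivity. To pass to the large volume scaling of \cite{F1}, take the volume to be $\ep^{-d}$.
\end{remark}

\subsection{Summary of the paper}
Section \ref{s.prelim} contains the hypotheses and the results we quote. In Section \ref{s.lip} we show that a solution which is almost minimal in tiny balls is Lipschitz at all larger scales. This is enough to compare the oscillating and homogenized resolvents on the same, possibly very rough, set. Section \ref{s.select} constructs a nearly optimal set to which these estimates apply, and proves Theorem \ref{t.rate}. The difficulty there is that a cost such as $\lambda_k$ gives no control of the lower eigenfunctions, although their eigenvalues may be as large as $\lambda_k$. Theorem \ref{t.law} is proved in Section \ref{s.law}.

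\subsection{Literature}
Optimal sets exist by Buttazzo and Dal Maso \cite{BD} in a container, and by Bucur \cite{Bu} and Mazzoleni and Pratelli \cite{MP} for the Laplacian on $\R^d$. Lipschitz eigenfunctions on optimal sets were obtained by Bucur, Mazzoleni, Pratelli and Velichkov \cite{BMPV}. They combine a two-phase monotonicity formula, following \cite{BHP}, with a maximum principle for the gradient. Section \ref{s.lip} applies that scheme to constant coefficient approximations of the two phases. We also borrow the truncation of the torsion function from \cite{Bu}. Degenerate costs are regularized in other ways in \cite{BMPV,KL}, and selection principles appear in \cite{CL,BDPV,F1}. The barrier we use is the one familiar from interior point methods. For a fixed measurable coefficient field see Snelson and Teixeira \cite{ST}.

Large scale regularity in homogenization goes back to Avellaneda and Lin \cite{AL}, and to \cite{AS,GNO} in random media. For free boundaries it was developed by Aleksanyan and Kuusi \cite{AK} for the random obstacle problem, and by Feldman \cite{F2} and Abedin and Feldman \cite{AF} for periodic one-phase and two-phase problems. The last two papers iterate minimality over all scales. The work closest to Theorem \ref{t.rate} is \cite{F1}, which combines \cite{F2} with the estimates of Kenig, Lin and Shen \cite{KLS} in Lipschitz domains.

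On a fixed domain, simple eigenvalues of random operators have Gaussian fluctuations. This was shown by Duerinckx \cite{Du}, building on \cite{DGO}, and by Biskup, Fukushima and K\"onig \cite{BFK} for random potentials. The martingale decomposition in Section \ref{s.law} follows \cite{BFK} and the work of Biskup, Salvi and Wolff \cite{BSW} on the effective conductance. We are not aware of an earlier rate for the optimal $\lambda_k$, or of an earlier limit law for \eqref{e.M}.

\section{Known results and preliminaries}\label{s.prelim}

\subsection{Notation and hypotheses}\label{s.notation}
A \emph{coefficient field} is a measurable field $b$ of symmetric matrices with $\Lambda^{-1}I\le b\le\Lambda I$. Our hypotheses on the medium are:
\begin{enumerate}[label=(a\arabic*)]
\item (Ellipticity) Every realization of $a$ is a coefficient field.
\item (Local dependence) There are i.i.d.\ variables $(\omega_z)_{z\in\Z^d}$, a number $r_0$ and a measurable map $\mathsf a$ with $a(z+x)=\mathsf a(x,(\omega_{z+y})_{|y|\le r_0})$ for $z\in\Z^d$ and $x\in[0,1)^d$.
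\end{enumerate}
A \emph{checkerboard} is the medium $a=\omega_zI$ on $z+[0,1)^d$. For a function $Y$ of $\omega$, we write $Y^z$ for its value after $\omega_z$ is replaced by an independent copy $\omega_z'$. Thus $a_\ep^z=a_\ep$ outside the ball $S_z$ with center $\ep z$ and radius $\ep(r_0+\sqrt d)$. All optimal values below are infima of functions of $b$ which are continuous under $L^1_{loc}$ convergence, so they are random variables.

Constants are \emph{universal} if they depend only on $d$ and $\Lambda$. From Section \ref{s.select} on, constants may also depend on $F$ and on a lower bound for the inradius of $D$. In probabilistic statements they may depend further on $D$, the medium and the moment $p$. Suprema and oscillations are essential, $\aL$ is the averaged $L^2$ norm, and $Q_b(v)=\int b\nabla v\cdot\nabla v$. Repeated indices are summed. We use the De Giorgi--Nash--Moser estimates freely.

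\subsection{Resolvents on quasi-open sets}
See \cite{V} for background. Let $U$ be quasi-open and bounded. We write $R_{U,b}f\in H^1_0(U)$ for the solution of $-\nabla\cdot b\nabla u=f$ in $U$, extended by zero. The eigenvalues of $R_{U,b}$ are $\tau_j(U,b)=1/\lambda_j(U,b)$, and
\begin{equation}\label{e.var}
\langle f,R_{U,b}f\rangle=\max_{v\in H^1_0(U)}\big[2\langle f,v\rangle-Q_b(v)\big].
\end{equation}
The following facts are standard.
\begin{enumerate}[label=(R\arabic*)]
\item If $u\in H^1_0(U)$, $v\in H^1(\R^d)$ and $|v|\le C|u|$, then $v\in H^1_0(U)$. In particular $H^1_0(B)\subset H^1_0(U)$ if $|u|$ is bounded away from zero on the ball $B$.
\item For $f\ge0$ the function $R_{U,b}f$ is nonnegative and increases with $U$. For $u=R_{U,b}f$ we have $-\nabla\cdot b\nabla u_\pm\le|f|$ on $\R^d$.
\item $\tau_1(U,b)\le\|R_{U,b}1\|_\infty\le C|U|^{2/d}$, and normalized eigenfunctions satisfy $\|u_j\|_\infty\le C\lambda_j^{d/4}$. If $U$ lies in a slab of width $t$ then $R_{U,b}1\le Ct^2$.
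\end{enumerate}
The slab bound is local boundedness of subsolutions in balls of radius a large multiple of $t$. If $u=R_{U,b}f$ and $\varphi\in H^1_0(B)$, then using $u+s\varphi$ in \eqref{e.var} for the set $U\cup B$ and optimizing in $s$ gives
\begin{equation}\label{e.ball}
\Big|\int b\nabla u\cdot\nabla\varphi-f\varphi\Big|^2\le Q_b(\varphi)\,\langle f,(R_{U\cup B,b}-R_{U,b})f\rangle.
\end{equation}

The next lemma takes the place of dilations in handling the volume constraint.

\begin{lemma}\label{l.shrink}
If $|U|\le1+s$ with $0\le s\le1$, then there is a quasi-open $U'\subset U$ with $|U'|\le1$ and $\tau_j(U',b)\ge\tau_j(U,b)-Cs$ for all $j$, where $C$ is universal.
\end{lemma}
\begin{proof}
Let $w=R_{U,b}1$ and $U_t=\{w>t\}$, so that $R_{U_t,b}1=(w-t)_+$. The operator $R_{U,b}-R_{U_t,b}$ is symmetric, preserves positivity and maps $1$ to $\min(w,t)$. By the Schur test its norm is at most $t$. If $|U_t|>1$, then the coarea formula and the isoperimetric inequality give
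\[ct\le\int_{\{0<w<t\}}|\nabla w|\le Cs^{1/2}Q_b(\min(w,t))^{1/2}=Cs^{1/2}\Big(\int\min(w,t)\Big)^{1/2}\le C(st)^{1/2}.\]
So we can take $U'=U_t$ with $t$ a large multiple of $s$.
\end{proof}

\subsection{Correctors}
\begin{definition}
A coefficient field $b$ is \emph{$\delta$-close} on $D$ to a constant coefficient field $\bar a$ if, on the $1$-neighborhood $D^+$ of $D$, there are functions $\phi_i\in H^1_{loc}$ and skew-symmetric matrix fields $\sigma_i$ with
\begin{equation}\label{e.corr}
b(e_i+\nabla\phi_i)=\bar ae_i+\nabla\cdot\sigma_i,\qquad 1\le i\le d,
\end{equation}
and $|\phi|+|\sigma|\le\delta$.
\end{definition}
The field $\bar a$ is $\delta$-close to itself. In general $x_i+\phi_i$ is $b$-harmonic, so $\phi$ is continuous, and $\|\nabla\phi\|_{\aL(B_r)}\le C$ if $r\ge\delta$ and $B_{2r}\subset D^+$. For smooth $\varphi$ the vector field $\nabla\cdot(\sigma_i\partial_i\varphi)$ is divergence free. This gives the usual two-scale identity: for $v\in H^1$ with compact support in $D^+$,
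\begin{equation}\label{e.two}
\int b\nabla v\cdot\nabla(\varphi+\phi_i\partial_i\varphi)=\int\bar a\nabla v\cdot\nabla\varphi+\int\nabla v\cdot(\phi_ib-\sigma_i)\nabla\partial_i\varphi.
\end{equation}

\begin{theorem}[{\cite[Theorems 3.3 and 4.1, Section 6.1]{AKM}; see also \cite{GO}}]\label{t.AKM}
Assume \textup{(a1)} and \textup{(a2)}. There are random $\phi,\sigma$ satisfying \eqref{e.corr} on $\R^d$ with $b=a$, where $\Delta\sigma_i$ is the curl of $a(e_i+\nabla\phi_i)$, and there are random variables $\mathcal X_z\ge r_0+\sqrt d$ with $\sup_{z\in\Z^d}\E\exp(c\mathcal X_z^c)<\infty$ for some $c>0$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|(\phi,\sigma)\|_{L^2(z+[0,1]^d)}\le\mathcal X_z\log^{1/2}(2+|z|)$.
\item If $v$ is $a$-harmonic in $B_R(z)$ and $\mathcal X_z\le r\le R$, then $\|\nabla v\|_{\aL(B_r(z))}\le C\|\nabla v\|_{\aL(B_R(z))}$.
\end{enumerate}
\end{theorem}

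The local $L^2$ bounds in (i) imply local $L^\infty$ bounds. For $\phi$ this is De Giorgi's theorem, which also bounds $r^{2-d-2\alpha}\int_{B_r}|a(e_i+\nabla\phi_i)|^2$ for $r\le1$ and some $\alpha>0$. The local Riesz potential of order one of the flux is therefore bounded, and it dominates $\sigma_i$ up to a harmonic function. In the periodic case $\phi$ and $\sigma$ are periodic, so $a_\ep$ is $C\ep$-close to $\bar a$ on every $D$.

In general, fix $q_0$ large. Let $\mathcal G_\ep$ be the event that $|\phi|+|\sigma|$ and $\mathcal X_z$ are at most $|\log\ep|^{q_0}$ throughout $B_{\ep^{-2}}$. By a union bound $\mathbb P(\mathcal G_\ep^c)$ is smaller than any power of $\ep$. On $\mathcal G_\ep$, for small $\ep$, the field $a_\ep$ is $\delta$-close to $\bar a$ on any fixed bounded set, with
\begin{equation}\label{e.delta}
\delta=\ep|\log\ep|^{q_0}.
\end{equation}
Finally, if $-\nabla\cdot a_\ep\nabla v=f$ in $B_s(\ep z)$ and $s\ge\ep\mathcal X_z$, then
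\begin{equation}\label{e.int}
\int_{S_z}|\nabla v|^2\le C(\ep\mathcal X_z)^d\big(\|\nabla v\|^2_{\aL(B_s(\ep z))}+s^2\|f\|_\infty^2\big).
\end{equation}
To see this, apply (ii) to the differences of the harmonic replacements of $v$ in consecutive dyadic balls, and sum.

\subsection{Two inequalities for constant coefficients}
We state both after a linear change of variables. The first is a consequence of the almost monotonicity formula.

\begin{theorem}[Caffarelli, Jerison, Kenig \cite{CJK}]\label{t.CJK}
Let $w_\pm\in H^1_{loc}(\R^d)$ be continuous, with $0\le w_\pm\le C_0$, $w_+w_-=0$ and $-\nabla\cdot\bar a\nabla w_\pm\le1$. Then for every ball $B$ of radius at most $1$
\[\|\nabla w_+\|_{\aL(B)}\|\nabla w_-\|_{\aL(B)}\le C(d,\Lambda,C_0).\]
\end{theorem}

\begin{theorem}[Brasco, De Philippis, Velichkov \cite{BDPV}]\label{t.FK}
If $|U|\le1$ then
\[\inf_x|U\Delta(x+E)|^2\le C\big(\lambda_1(U,\bar a)-\lambda_1(E,\bar a)\big).\]
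\end{theorem}
This form follows from the one for open sets of unit volume by scaling and outer approximation.

\section{Lipschitz estimate from minimality at small scales}\label{s.lip}

In this section constants are universal. We take $\delta$ small and call
\begin{equation}\label{e.rho}
\rho=K\delta|\log\delta|,
\end{equation}
where the universal constant $K$ is fixed in the first proof. Let $U\subset D$ be quasi-open with $|U|\le2$, let $|f|\le{\bf 1}_U$, and let $u=R_{U,b}f$. For $N\ge1$ we say that $u$ is \emph{$N$-minimal} if
\begin{equation}\label{e.min}
\Big|\int b\nabla u\cdot\nabla\varphi\Big|\le N|B|^{1/2}\|\nabla\varphi\|_{L^2}
\end{equation}
for all balls $B\subset D$ of radius at most $20\rho$ and all $\varphi\in H^1_0(B)$. The function $u$ may change sign.

\begin{proposition}\label{p.lip}
If $b$ is $\delta$-close to $\bar a$ on $D$ and $u$ is $N$-minimal, then
\[\rho^{-1}\osc_{B_\rho(x)}u+\|\nabla u\|_{\aL(B_\rho(x))}\le CN\quad\text{for all }x\in\R^d.\]
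\end{proposition}

\begin{proposition}\label{p.transfer}
Suppose that one of the fields $b,b'$ is $\bar a$ and the other is $\delta$-close to $\bar a$ on $D$. If $u=R_{U,b}f$ is $N$-minimal, then there is $\hat u\in H^1_0(U)$ with
\begin{equation}\label{e.hat}
\|\hat u-u\|_\infty\le CN\rho\quad\text{and}\quad Q_{b'}(\hat u)\le Q_b(u)+CN\rho.
\end{equation}
Consequently, by \eqref{e.var}, $\langle f,R_{U,b'}f\rangle\ge\langle f,R_{U,b}f\rangle-CN\rho$.
\end{proposition}

\subsection{Proof of Proposition \ref{p.lip}}
Call $L=N+\sup_x\rho^{-1}\osc_{B_\rho(x)}u$, which is finite since $|u|\le C$. We will bound $L$ by $CN$ plus a small multiple of itself. Let $\kappa\in(0,\frac12)$ be a parameter, and set $K=\kappa^{-d-1}$ and $r=\kappa\rho$. The constants $C$ in this proof do not depend on $\kappa$.

\medskip
\noindent{\bf Step 1.} (The boundary of the container) We claim that
\begin{equation}\label{e.bdry}
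|u|\le C(\operatorname{dist}(\cdot,\partial D)+\delta).
\end{equation}
We have $|u|\le w=R_{U,b}1$. Let $n$ be the inner normal of a supporting hyperplane at $x_0\in\partial D$. The function $\ell(y)=n\cdot(y-x_0+\phi(y))+\delta$ is $b$-harmonic, and $\ell(y)\ge n\cdot(y-x_0)>0$ in $D$. Call $\beta(t)=\sup_Dw/\max(\ell,t)$. Then $(w-\beta(2t)\ell)_+$ vanishes outside the intersection of $U$ with a slab of width $2t$. By the maximum principle and (R3) it is at most $Ct^2$. Hence $\beta(t)\le\beta(2t)+Ct$. Since $\beta(1)\le C$ we get $w\le C\ell$, and \eqref{e.bdry} follows.

\medskip
\noindent{\bf Step 2.} (Harmonic approximation) For every $x$ there is a $b$-harmonic function $h$ with
\begin{equation}\label{e.h}
|u-h|\le CN\rho\quad\text{in }B_{10\rho}(x).
\end{equation}
If $B_{20\rho}(x)\not\subset D$, take $h=0$ and use \eqref{e.bdry}. Otherwise let $h$ be the harmonic replacement of $u$ in $B_{20\rho}(x)$. For $y\in B_{10\rho}(x)$ and $t\le\rho$ let $h_t$ be the harmonic replacement in $B_t(y)$. By \eqref{e.min} and the Poincar\'e inequality, $\|u-h_t\|_{\aL(B_t(y))}\le CNt$, and similarly for $h$. Local boundedness gives
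\[|h(y)-h_\rho(y)|\le CN\rho,\qquad|h_t(y)-h_{t/2}(y)|\le CNt,\]
and also $h_t(y)\to u(y)$ at every $L^2$ Lebesgue point. Summing over dyadic $t$ proves \eqref{e.h}.

It follows that, for a universal $\alpha\in(0,1)$,
\begin{equation}\label{e.apriori}
\osc_{B_r(x)}u\le C(\kappa^\alpha L+N)\rho\quad\text{and}\quad\|\nabla u\|_{\aL(B_\rho(x))}\le CL.
\end{equation}
The first bound is the H\"older estimate for $h$. For the second, use Caccioppoli's inequality for $h$ together with \eqref{e.min} if $B_{20\rho}(x)\subset D$, and for the subsolutions $u_\pm$ otherwise.

\medskip
\noindent{\bf Step 3.} (Homogenization of each phase) Call $\mu_\pm=-\nabla\cdot b\nabla u_\pm$. These distributions have compact support and total mass zero, and $|f|-\mu_\pm\ge0$ by (R2). Testing this inequality with cutoff functions and using \eqref{e.apriori} shows that they are measures with
\begin{equation}\label{e.mass}
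|\mu_\pm|(\R^d)\le4\quad\text{and}\quad|\mu_\pm|(B_s(x))\le CLs^{d-1}\quad\text{for }\rho\le s\le1.
\end{equation}
Let $\eta_r$ be a standard even mollifier supported in $B_r$. Let $\Gamma_r$ be the convolution of $\eta_r$ with the fundamental solution of $-\nabla\cdot\bar a\nabla$, so $|\nabla^j\Gamma_r(x)|\le C(r+|x|)^{2-d-j}$ for $j=1,2$. Define
\[v_\pm=\Gamma_r*\mu_\pm,\quad\text{so that}\quad-\nabla\cdot\bar a\nabla v_\pm=\eta_r*\mu_\pm\le1.\]
Apply \eqref{e.two} to $u_\pm$ and $\varphi=\Gamma_r(x-\cdot)$. Then sum over dyadic annuli, using \eqref{e.apriori}, \eqref{e.mass} and $\|\nabla u\|_{L^2}\le C$:
\begin{align*}
|v_\pm-\eta_r*u_\pm|(x)&\le C\delta\int\frac{d|\mu_\pm|(y)}{(r+|x-y|)^{d-1}}+C\delta\int\frac{|\nabla u(y)|\,dy}{(r+|x-y|)^d}\\
&\le C\kappa^{-d}L\delta|\log\delta|=C\kappa L\rho.
\end{align*}
Therefore
\begin{equation}\label{e.v}
\|v_\pm-u_\pm\|_\infty\le\mathcal E:=C_1(\kappa^\alpha L+N)\rho.
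\end{equation}
We take $C_1\ge1$ large enough that $\mathcal E$ also bounds the right side of \eqref{e.h}.

\medskip
\noindent{\bf Step 4.} (Growth near the zero set) We claim that
\begin{equation}\label{e.growth}
\inf_{B_\rho(x)}|u|=0\quad\text{implies}\quad\sup_{B_{3\rho}(x)}|u|\le C\mathcal E.
\end{equation}
There is $y\in\overline{B_\rho(x)}$ with $|h(y)|\le\mathcal E$. Call $s_\pm=\sup_{B_{4\rho}(x)}h_\pm$. Harnack's inequality for $s_\pm\mp h$ gives, for each sign separately,
\begin{equation}\label{e.harnack}
\sup_{B_{3\rho}(x)}|h|\le C(s_\pm+\mathcal E).
\end{equation}
So it is enough to show $\min(s_+,s_-)\le C\mathcal E$, and we may assume that both $s_\pm$ exceed a large multiple of $\mathcal E$.

Local boundedness gives $\|h_\pm\|_{\aL(B_{5\rho}(x))}\ge c_0s_\pm$. By \eqref{e.harnack} and the H\"older estimate, $|h|\le c_0s_\pm/4$ on a ball $B_{c\rho}(y)$. The functions $w_\pm=(v_\pm-\mathcal E)_+$ are within $3\mathcal E$ of $h_\pm$, so the Poincar\'e inequality yields
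\[\rho\|\nabla w_\pm\|_{\aL(B_{5\rho}(x))}\ge cs_\pm.\]
Since $w_\pm\le u_\pm$, these functions satisfy the hypotheses of Theorem \ref{t.CJK}. Hence $s_+s_-\le C\rho^2\le C\mathcal E^2$, which proves \eqref{e.growth}.

\medskip
\noindent{\bf Step 5.} (Maximum principle) Let $O$ be the bounded open set of points $x$ such that $|u|$ is bounded away from zero near $\overline{B_{\rho/2}(x)}$. By (R1), $\eta_r(x-\cdot)\in H^1_0(U)$ for $x\in O$. Thus
\[\tilde v=v_+-v_--\Gamma_r*f\]
is $\bar a$-harmonic in $O$. Note also that $|\nabla\Gamma_r*f|\le C$. For $|y|\le2\rho$ the function $\tilde v(\cdot+y)-\tilde v$ is $\bar a$-harmonic in $O\cap(O-y)$. Outside this set it is bounded by $C\mathcal E$, because of \eqref{e.v} and \eqref{e.growth}. So it is bounded by $C\mathcal E$ everywhere, and so is $u(\cdot+y)-u$. We have shown that $L\le C(\kappa^\alpha L+N)$. Fix $\kappa$ small and universal to get $L\le CN$, and conclude with \eqref{e.apriori}. \qed

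\subsection{Proof of Proposition \ref{p.transfer}}
It suffices to find $v\in H^1_{loc}(\R^d)$ satisfying the two bounds \eqref{e.hat}. Indeed, the truncation $\hat u=\operatorname{sgn}(v)(|v|-\|v-u\|_\infty)_+$ has no more energy than $v$ and satisfies $|\hat u|\le|u|$, so it lies in $H^1_0(U)$. We keep the notation of the previous proof and call $\mu=\mu_+-\mu_-$.

If $b'=\bar a$, take $v=\Gamma_r*\mu$. The first bound is \eqref{e.v}. Since $\mu$ has mass zero, $v$ decays and we can integrate by parts:
\[Q_{\bar a}(v)-Q_b(u)=\langle\mu,\eta_r*v-u\rangle\le|\mu|(\R^d)\,\|\eta_r*v-u\|_\infty\le CN\rho.\]

If $b=\bar a$, let $\phi,\sigma$ be the correctors of $b'$. Call $u_r=\eta_r*u=\Gamma_r*\mu$ and take $v=u_r+\phi_i\partial_iu_r$. We have $r\ge\delta$ and
\[\sup_{B_r(x)}\big(|\nabla u_r|+r|\nabla^2u_r|\big)\le C\|\nabla u\|_{\aL(B_{2r}(x))}\le CN.\]
This gives $\|v-u\|_\infty\le CN\rho$, $\|\nabla v\|_{\aL(B_r(x))}\le CN$ and $\|\nabla v\|_{L^2}\le C$. By \eqref{e.two} with $\varphi=u_r$,
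\begin{align*}
Q_{b'}(v)&=Q_{\bar a}(u_r)+\int\phi_i\partial_iu_r\,(\eta_r*\mu)+\int\nabla v\cdot(\phi_ib'-\sigma_i)\nabla\partial_iu_r\\
&\le Q_{\bar a}(u)+CN\delta+C\delta\iint\frac{|\nabla v(x)|\,dx}{(r+|x-y|)^d}\,d|\mu|(y).
\end{align*}
The inner integral is at most $CN|\log\delta|$, which gives the second bound. \qed

\section{A selection principle for general spectral functionals}\label{s.select}

We now build a nearly optimal set on which each of the first $k$ eigenfunctions is $N$-minimal. The constant $N$ may be large, but only for an eigenvalue which has room to increase without affecting the cost.

\subsection{The barrier problem}
Call $\Phi(t)=F(1/t_1,\dots,1/t_k)$. For a small $\theta>0$ and a large constant $A$, let $M^\theta(b)$ be the infimum of
\[J_b(U,t)=\Phi(t)+A(|U|-1)_+-\theta\sum_{j=1}^k\log g_j,\qquad g_j=\tau_j(U,b)-t_j,\]
over quasi-open $U\subset D$ and $t_1\ge\dots\ge t_k>0$ with all $g_j>0$.

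\begin{lemma}\label{l.barrier}
One can fix $A$ so that, for all small $\theta$ and every coefficient field $b$, $J_b$ has a minimizer $(U,t)$ with $|U|\le2$, $t_k\ge c$ and $g_j\ge c\theta$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $s\ge0$ is small and $b'$ is a coefficient field with $\tau_j(U,b')\ge t_j-s$ for all $j\leq k$, then $M(b')\le M^\theta(b)+C(s+\theta)$.
\item $|M^\theta(b)-M(b)|\le C\theta|\log\theta|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Testing with a ball gives $M(b)\le C$. By (R3) and the growth of $F$, nearly optimal sets $V$ have $c\le\tau_j(V,b)\le C$ for $j\le k$. The choice $t_j=\tau_j(V,b)-\theta$ then shows that $M^\theta(b)\le M(b)+C\theta|\log\theta|$.

The barrier term is at least $-C\theta\log(2+|U|)$. So for large $A$, any nearly optimal pair has $|U|\le1+C/A$ and $c\le t_k\le t_1\le C$, with constants independent of $A$.

Along a minimizing sequence $(U_n,t^n)$ the gaps $g_j$ stay away from zero. After passing to a subsequence, $t^n\to t$, and the first $k$ eigenfunctions converge weakly in $H^1_0(D)$ and strongly in $L^2$ to orthonormal functions $v_j$. Let $U=D\cap\bigcup_j\{v_j\ne0\}$. Then $|U|\le\liminf|U_n|$, and $\tau_j(U,b)\ge\limsup\tau_j(U_n,b)$ by the min-max principle. So $(U,t)$ is a minimizer. Lowering every $t_j$ by $\theta$ gives $\sum_j\log(1+\theta/g_j)\le C$, so $g_j\ge c\theta$.

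For (i), Lemma \ref{l.shrink} gives $M(b')\le\Phi(t)+Cs+C(|U|-1)_+$ with $C$ independent of $A$. We choose $A\ge C$. The case $b'=b$, $s=0$ completes the proof of (ii).
\end{proof}

Fix such a minimizer and orthonormal eigenfunctions $u_1,\dots,u_k$ of $U$. They are bounded by (R3), so Section \ref{s.lip} applies to them after division by a constant.

\begin{lemma}\label{l.minimal}
If $A|B_{20\rho}|\le\theta$, then $R_{U,b}u_j$ is $N$-minimal with $N=C(g_j/\theta)^{1/2}$.
\end{lemma}
\begin{proof}
Let $B\subset D$ have radius at most $20\rho$. Write $\tau_i=\tau_i(U,b)$ and $\tilde\tau_i=\tau_i(U\cup B,b)\ge\tau_i$. Comparison with $(U\cup B,t)$ gives
\[\prod_{i\le k}\Big(1+\frac{\tilde\tau_i-\tau_i}{g_i}\Big)\le e^{A|B|/\theta}\le1+\frac{2A|B|}\theta.\]
Consider the $j\times j$ matrices
\[Z=\operatorname{diag}(\tau_i-t_j)>0,\qquad Y=\big(\langle u_i,(R_{U\cup B,b}-R_{U,b})u_l\rangle\big)_{i,l\le j}\ge0.\]
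By min-max, the $i$-th largest eigenvalue of $Z+Y$ is at most $\tilde\tau_i-t_j$. Also $\tau_i-t_j\ge g_i$ for $i\le j$, because the $t_i$ are ordered. Hence
\[1+\frac{Y_{jj}}{g_j}\le\det(I+Z^{-1/2}YZ^{-1/2})\le\prod_{i\le j}\frac{\tilde\tau_i-t_j}{\tau_i-t_j}\le1+\frac{2A|B|}\theta,\]
with no sum over $j$. Now apply \eqref{e.ball} with $f=u_j$. The term $\int u_j\varphi$ is bounded by $C|B|^{1/2}\|\nabla\varphi\|_{L^2}$, which is acceptable since $g_j\ge c\theta$.
\end{proof}

For $f=\sum_{i\le j}c_iu_i$ with $\sum c_i^2=1$ we will use the inequality
\begin{equation}\label{e.gamma}
\gamma(f):=\langle f,R_{U,b}f\rangle-t_j\ge\max\Big(g_j,\sum_{i\le j}c_i^2g_i\Big).
\end{equation}

\subsection{The convergence rate}
\begin{theorem}\label{t.det}
If a coefficient field $a$ is $\delta$-close to $\bar a$ on $D$ and $\delta\le\frac12$, then
\[|M(a)-M(\bar a)|\le C\delta|\log\delta|^{3/2}.\]
The constant depends only on $d$, $\Lambda$, $F$ and a lower bound for the inradius of $D$.
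\end{theorem}
\begin{proof}
We may assume that $\delta$ is small. Let $\{b,b'\}=\{a,\bar a\}$, and let $(U,t)$ minimize $J_b$ with $\theta=\delta|\log\delta|^{1/2}$. Since $d\ge2$, Lemma \ref{l.minimal} applies. For $f$ as in \eqref{e.gamma}, it shows that $R_{U,b}f$ is $N$-minimal with $N=C(\gamma(f)/\theta)^{1/2}$. By Proposition \ref{p.transfer},
\[\langle f,R_{U,b'}f\rangle\ge t_j+\gamma(f)-C\rho\,(\gamma(f)/\theta)^{1/2}\ge t_j-C\rho^2/\theta.\]
This holds on the unit sphere of a $j$-dimensional space, so $\tau_j(U,b')\ge t_j-C\rho^2/\theta$. Lemma \ref{l.barrier} gives
\[M(b')\le M(b)+C\theta|\log\theta|+C\rho^2/\theta\le M(b)+C\delta|\log\delta|^{3/2}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{t.rate}}
Since $M_\ep$ is bounded, we may assume that $\ep$ is small and neglect the event $\mathcal G_\ep^c$. The rates follow from Theorem \ref{t.det}, with $\delta$ as in \eqref{e.delta} in general and $\delta=C\ep$ in the periodic case. In the periodic case the constant is uniform over $D=B_n$. Cutting off eigenfunctions shows that the optimal values in $B_n$ decrease to the one in $\R^d$.

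It remains to bound the variance. From here on $\delta$ and $\rho$ are given by \eqref{e.delta} and \eqref{e.rho}. Take $\theta=\ep^{3d/4}$ and $Y=M^\theta(a_\ep)$. By Lemma \ref{l.barrier}(ii) it is enough to bound $\Var Y$, and the Efron--Stein inequality gives
\begin{equation}\label{e.ES}
\Var Y\le\sum_z\E(Y^z-Y)_+^2.
\end{equation}
Only the $O(\ep^{-d})$ sites with $S_z\cap D\ne\emptyset$ contribute.

We work on $\mathcal G_\ep$, with a minimizer $(U,t)$ for $b=a_\ep$. Call $v_j=(\theta/g_j)^{1/2}u_j$. These functions solve equations in $U$ with right side bounded by $C$. By Lemma \ref{l.minimal} they satisfy the conclusion of Proposition \ref{p.lip} with $N=C$. In particular
\[I_z:=\sum_{j\le k}\int_{S_z}|\nabla v_j|^2\le C\rho^d\ll\theta.\]
For $f$ as in \eqref{e.gamma}, using $R_{U,b}f$ as a test function in \eqref{e.var} gives
\[\langle f,R_{U,a_\ep^z}f\rangle-t_j\ge\gamma(f)-C\sum_{i\le j}c_i^2\int_{S_z}|\nabla u_i|^2\ge\Big(1-\frac{CI_z}\theta\Big)\gamma(f)\ge\Big(1-\frac{CI_z}\theta\Big)g_j.\]
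So $(U,t)$ is admissible for $a_\ep^z$, and $Y^z-Y\le CI_z$.

Fix $j$ and divide the sites into two classes. If $|v_j|$ is bounded away from zero on $B_\rho(\ep z)$, then $v_j$ solves its equation in that ball, and \eqref{e.int} gives $\int_{S_z}|\nabla v_j|^2\le C(\ep\mathcal X_z)^d$. At the other sites $|v_j|\le C\rho$ on $S_z$. Testing the equation with the truncation of $v_j$ at height $C\rho$ gives
\[\int_{\{|v_j|\le C\rho\}}|\nabla v_j|^2\le C\rho.\]
So the integrals over these other sites add up to at most $C\rho$, and each of them is at most $C\rho^d$. Altogether
\[\sum_zI_z^2\le C\ep^{2d}\sum_z\mathcal X_z^{2d}+C\rho^{d+1}.\]
The right side has expectation at most $C\ep^d$, and we conclude by \eqref{e.ES}. \qed

\section{Fluctuations of the optimal principal eigenvalue}\label{s.law}

In this section $F=\lambda_1$, $\lambda_0=\lambda_1(E,\bar a)$, and $\ep$ is small. We use two mesoscopic scales,
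\[h=\ep^{\frac1{4d}}\quad\text{and}\quad r=h^{\frac1{2d+4}},\qquad\text{so that }\ep\ll\delta\ll\rho\ll h\ll r\ll1.\]
The idea is to pin the position of the set. For $x\in\ep\Z^d$ define
\[m_x=\min\{\lambda_1(U,a_\ep):\ U\subset x+(1+h)E\text{ quasi-open},\ |U|\le1\}.\]
This minimum and $M_\ep$ are attained, by the compactness argument in Lemma \ref{l.barrier}. All the $m_x$ have the same law. So whatever deterministic boundary correction they contain, it is the same at every position.

\subsection{Outline of the argument}
We prove parts (i) and (ii) of Theorem \ref{t.law} here, using three lemmas whose proofs follow. Part (iii) is in Appendix \ref{s.examples}.

\medskip
\noindent{\bf Step 1.} (Localization) First we describe the optimizers.

\begin{lemma}\label{l.local}
On $\mathcal G_\ep$, let $U$ be optimal for $M_\ep$ or for $m_0$, with normalized eigenfunction $u\ge0$. Then $u$ satisfies the conclusion of Proposition \ref{p.lip} with $N=C$. Moreover:
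\begin{enumerate}[label=\textup{(\roman*)}]
\item In the case of $m_0$, $\|u-\psi\|_\infty\le Cr^2$.
\item In the case of $M_\ep$, there is $x\in\ep\Z^d$ with $|U\Delta(x+E)|\le C\rho^{1/2}$ and $m_x\le M_\ep+C\ep^d$.
\end{enumerate}
\end{lemma}

\noindent{\bf Step 2.} (The effect of one site) Fix $z\in\Z^d$ and write $b=a_\ep$, $b'=a_\ep^z$. Let $B=B_s(\ep z)\supset S_z$. For $v\in H^1(B)$ let $Hv$ and $H'v$ be its $b$-harmonic and $b'$-harmonic replacements in $B$. Define the symmetric form
\begin{align*}
P(v,w)&=\int_Bb\nabla Hv\cdot\nabla Hw-\int_Bb'\nabla H'v\cdot\nabla H'w\\
&=\int_{S_z}(b-b')\nabla Hv\cdot\nabla H'w.
\end{align*}
The two expressions agree because $H-H'$ takes values in $H^1_0(B)$. Let $\mathcal G_\ep^z$ be the good event for the resampled medium. On $\mathcal G_\ep\cap\mathcal G_\ep^z$, for $|\ep z|\le C$ and $s\ge2\delta$, the maximum principle, Caccioppoli's inequality and \eqref{e.int} give
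\begin{equation}\label{e.P}
|P(v,w)|\le C\delta^ds^{-2}\osc_Bv\,\osc_Bw.
\end{equation}
Write $l_e(x)=e\cdot x$. For $B=B_{\ep n}(\ep z)$ define the symmetric matrix $T_z^n$ by
\[\ep^d\,e\cdot T_z^ne=P(l_e,l_e).\]
By scaling, $T^n_z$ does not depend on $\ep$.

\begin{lemma}\label{l.T}
There are random matrices $T_z$ with $\|T_z^n-T_z\|_{\Lp}\le Cn^{-1/2}$ for all $p<\infty$ and large $n$.
\end{lemma}

Order $\Z^d$ lexicographically, let $\mathcal F_z=\sigma(\omega_y:y\le z)$, and set
\begin{equation}\label{e.Q}
\xi_z=\E[T_z\mid\mathcal F_z],\qquad\mathcal Q(\Sigma,\Sigma')=\E[(\Sigma:\xi_0)(\Sigma':\xi_0)].
\end{equation}
Each $T_z^n$ is bounded and has the form $Y-Y^z$. So the $\xi_z$ are martingale differences with all moments. They are translates of one function of $\omega$, hence stationary and ergodic.

\medskip
\noindent{\bf Step 3.} (Linearization) Define
\[G_\ep(x)=\ep^{-d/2}\sum_z\xi_z:\int_{\ep z+[0,\ep)^d}\Psi(y-x)\,dy.\]

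\begin{lemma}\label{l.linear}
For all $p<\infty$ and $x\in\ep\Z^d$,
\[\|\ep^{-d/2}(m_x-\E m_0)-G_\ep(x)\|_{\Lp}\le Cr^{1/3}.\]
\end{lemma}
Here $r$ is a power of $\ep$ and $p$ is arbitrary. So the maximum of this error over the $O(\ep^{-d})$ lattice points of a bounded set tends to zero in every $\Lp$.

\medskip
\noindent{\bf Step 4.} (Convergence of $G_\ep$) For martingale differences $Y_z$ and $p\ge2$, the Burkholder and Minkowski inequalities give
\begin{equation}\label{e.burk}
\Big\|\sum_zY_z\Big\|_{\Lp}^2\le C\sum_z\|Y_z\|_{\Lp}^2.
\end{equation}
Since $\Psi$ is smooth on $\overline E$ and zero outside, $\|G_\ep(x)\|_{\Lp}\le C$ and
\[\|G_\ep(x)-G_\ep(x')\|_{\Lp}\le C\|\Psi(\cdot-x)-\Psi(\cdot-x')\|_{L^2}\le C|x-x'|^{1/2}.\]
By Kolmogorov's criterion the local $C^{1/3}$ norms of $G_\ep$ are bounded in every $\Lp$.

Now replace $\Psi(\cdot-x)$ in the definition of $G_\ep(x)$ by a continuous, compactly supported field $\Sigma$. By the ergodic theorem, the sum of the squares of the terms converges in $L^1(\mathbb P)$ to $\int\mathcal Q(\Sigma,\Sigma)$. The sum of their fourth moments is $O(\ep^d)$. The martingale central limit theorem \cite[Theorem 3.2]{HH} gives a centered Gaussian limit with variance $\int\mathcal Q(\Sigma,\Sigma)$. By \eqref{e.burk} this extends to $\Sigma\in L^2$, and so to linear combinations of translates of $\Psi$. Hence $G_\ep\to G$ in law, locally uniformly.

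\medskip
\noindent{\bf Step 5.} (Conclusion) Call $Z_\ep=\ep^{-d/2}(M_\ep-\E m_0)$, and write $o(1)$ for errors which tend to zero in every $\Lp$. Every point of $X$ is within $Ch$ of some $x\in\ep\Z^d$ with $x+(1+h)E\subset D$. To see this, move it toward a fixed interior point of $X$ and use the convexity of $D$. For such $x$ we have $M_\ep\le m_x$. By Steps 3 and 4,
\[Z_\ep\le\min_XG_\ep+o(1).\]
Conversely, let $x_\ep$ be the point given by Lemma \ref{l.local}(ii). Since $|(x_\ep+E)\setminus D|\le C\rho^{1/2}$, compactness shows that $\operatorname{dist}(x_\ep,X)\to0$ uniformly on $\mathcal G_\ep$. Therefore
\[Z_\ep\ge G_\ep(x_\ep)-o(1)\ge\min_XG_\ep-o(1).\]
Thus $Z_\ep=\min_XG_\ep+o(1)$, which proves (i).

Suppose that $\mathcal Q\ne0$. Then $e\mapsto\E(e\cdot\xi_0e)^2$ is a nonzero polynomial, so $\mathcal Q(\Psi,\Psi)>0$ almost everywhere in $E$. Integrating over $(x+E)\setminus(x'+E)$ we find
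\begin{equation}\label{e.nondeg}
\Var(G(x)-G(x'))>0\quad\text{for }x\ne x'.
\end{equation}
A continuous Gaussian process with this property almost surely has a unique minimum point on a compact set \cite[Lemma 2.6]{KP}. We showed that $G_\ep(x_\ep)=\min_XG_\ep+o(1)$. So $x_\ep\to x_*$ in law, jointly with $G_\ep\to G$, and Lemma \ref{l.local}(ii) gives the convergence of $U_\ep$.

Finally, suppose that $\min_XG$ were Gaussian. Since it lies below $G(x)$, comparing lower tails shows that its variance is at least $\Var G(0)$. The Gaussian Poincar\'e inequality gives the reverse bound, with equality only if $\min_XG$ is an affine function of the underlying noise. Then each $G(x)-\min_XG$ would be Gaussian and nonnegative, hence constant. This contradicts \eqref{e.nondeg}. \qed

\subsection{Proof of Lemma \ref{l.local}}
Let $B$ be a ball in the relevant container with $|B|\le1$. By Lemma \ref{l.shrink} and the optimality of $U$,
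\[\langle u,(R_{U\cup B,a_\ep}-R_{U,a_\ep})u\rangle\le\tau_1(U\cup B,a_\ep)-\tau_1(U,a_\ep)\le C|B|.\]
So $u$ is $C$-minimal by \eqref{e.ball}, and Proposition \ref{p.lip} applies. The function $\psi$ is Lipschitz, so it is $C$-minimal for $\bar a$. Proposition \ref{p.transfer}, applied to an admissible translate of $E$, gives $\lambda_1(U,a_\ep)\le\lambda_0+C\rho$. Applied to $U$, it gives $\hat u\in H^1_0(U)$ with
\begin{equation}\label{e.near}
\|\hat u-u\|_\infty\le C\rho\quad\text{and}\quad Q_{\bar a}(\hat u)\le\lambda_0+C\rho.
\end{equation}

(i) Here $\hat u\in H^1_0((1+h)E)$, and this ellipsoid has principal eigenvalue $(1+h)^{-2}\lambda_0$. By its spectral gap, $\hat u$ is within $Ch^{1/2}$ in $L^2$ of a normalized principal eigenfunction. The sign is determined by $u\ge0$. Hence $\|u-\psi\|_{L^2}\le Ch^{1/2}$. The oscillation bound then gives
\[\|u-\psi\|_\infty\le Cs+Cs^{-d/2}h^{1/2}\quad\text{for }s\ge\rho,\]
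and we take $s=h^{1/(d+2)}=r^2$.

(ii) By \eqref{e.near} and Theorem \ref{t.FK}, $|U\Delta(x+E)|\le C\rho^{1/2}$ for some $x$, which we may round to $\ep\Z^d$. Let $s$ be a large multiple of $\rho^{1/(2d)}$. If $B_{2s}(y)$ does not meet $x+E$, then $U$ fills only a small fraction of it. Since $-\nabla\cdot a_\ep\nabla u\le Cu$ on $\R^d$, local boundedness gives
\[\sup_{B_s(y)}u\le C\|u\|_{\aL(B_{2s}(y))}\le\tfrac12\sup_{B_{2s}(y)}u.\]
Iterating, $u\le Ce^{-ch/s}\le\ep^d$ outside $x+(1+\frac h2)E$. So $(u-\ep^d)_+$ is a test function for $m_x$, and its Rayleigh quotient is at most $M_\ep+C\ep^d$. \qed

\subsection{Proof of Lemma \ref{l.T}}
By stationarity take $z=0$. Let $n\le n'\le2n$ and $|e|=1$. Choose $\ep=1/n$, so that $B=B_1$, and work on $\mathcal G_\ep\cap\mathcal G_\ep^0$. Let $v$ be the $b$-harmonic replacement of $l_e$ in the larger ball $B_{n'/n}$. Comparison with the corrected linear function gives $|v-l_e|\le2\delta$. Replacing $v$ by $H'v$ inside $B$ produces a competitor for the $b'$ energy in the larger ball. Together with \eqref{e.P} this gives
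\[\ep^d\,e\cdot T_0^{n'}e\ge P(v,v)\ge\ep^d\,e\cdot T_0^ne-C\delta^{d+1}.\]
Exchanging $b$ and $b'$ gives the opposite inequality. Off the good events both matrices are bounded by $Cn^d$. Thus $\|T_0^{n'}-T_0^n\|_{\Lp}\le Cn^{-1/2}$, and we sum over dyadic scales. \qed

\subsection{Proof of Lemma \ref{l.linear}}
By stationarity take $x=0$. Let $u$ be the eigenfunction of an optimal set $U$ for $m_0$. Fix a site $z$ with $|\ep z|\le C$, and work on $\mathcal G_\ep\cap\mathcal G_\ep^z$. Use the optimal eigenfunction of each medium as a test function for the other. By Lemma \ref{l.local},
\begin{equation}\label{e.crude}
|m_0-m_0^z|\le C\rho^d.
\end{equation}

Call $z$ \emph{interior} if $B_{2r}(\ep z)\subset E$. For such $z$, with $e=\nabla\psi(\ep z)$, we claim that
\begin{equation}\label{e.fine}
|m_0-m_0^z-\ep^d\,e\cdot T_z^{r/\ep}e|\le C\delta^dr.
\end{equation}
Take $B=B_r(\ep z)$. By Lemma \ref{l.local}(i), $u\ge cr$ on $B$ and $\osc_B(u-l_e)\le Cr^2$. In particular $H^1_0(B)\subset H^1_0(U)$. Write $u=Hu+u_0$ in $B$, so that $u_0\in H^1_0(B)$ and $-\nabla\cdot b\nabla u_0=m_0u$. By \eqref{e.int},
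\[\int_{S_z}|\nabla u_0|^2\le C\delta^dr^2\quad\text{and}\quad\int_{S_z}|\nabla H'u|^2\le C\delta^d.\]
Let $\tilde u\in H^1_0(U)$ equal $H'u+u_0$ in $B$ and $u$ elsewhere. Harmonic functions are orthogonal to $H^1_0(B)$ in their own energy, so
\[Q_{b'}(\tilde u)=m_0-P(u,u)+\int_{S_z}(b'-b)\nabla u_0\cdot\nabla u_0\le m_0-P(u,u)+C\delta^dr^2.\]
For the same reason
\[m_0\int u(\tilde u-u)=\int_Bb\nabla u_0\cdot\nabla(H'u-Hu)=\int_{S_z}(b-b')\nabla u_0\cdot\nabla H'u,\]
so that $\|\tilde u\|_{L^2}^2\ge1-C\delta^dr$. Finally \eqref{e.P} gives $|P(u,u)-P(l_e,l_e)|\le C\delta^dr$. The Rayleigh quotient of $\tilde u$ now shows that
\[m_0^z\le m_0-P(l_e,l_e)+C\delta^dr.\]
Exchanging $b$ and $b'$ changes the sign of $P$ and gives the other half of \eqref{e.fine}.

Now define
\[\Delta_z=m_0-m_0^z-T_z:\int_{\ep z+[0,\ep)^d}\Psi.\]
Since $m_0$ is bounded and $T_z$ has all moments, the complements of the good events are negligible. At the $O(\ep^{-d})$ interior sites, \eqref{e.fine} and Lemma \ref{l.T} give $\|\Delta_z\|_{\Lp}\le C\delta^dr$. There are $O(r\ep^{-d})$ other sites with $\Delta_z\not\equiv0$, and there \eqref{e.crude} gives $\|\Delta_z\|_{\Lp}\le C\rho^d$. The martingale decomposition $m_0-\E m_0=\sum_z\E[m_0-m_0^z\mid\mathcal F_z]$ yields
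\[m_0-\E m_0-\ep^{d/2}G_\ep(0)=\sum_z\E[\Delta_z\mid\mathcal F_z].\]
The terms on the right are martingale differences. By \eqref{e.burk} their sum has norm at most $C\ep^{-d/2}\rho^dr^{1/2}\le C\ep^{d/2}r^{1/3}$. \qed

\appendix
\section{Computations for examples}\label{s.examples}

\subsection{Proof of Theorem \ref{t.law}(iii)}
Let $a$ be a nonconstant checkerboard, let $|e|=1$, and call $v=l_e+e\cdot\phi$. Take $z=0$, $\ep=1/n$ and $B=B_1$. Using $Hl_e$ as a competitor for the resampled energy gives
\[P(l_e,l_e)\ge(\omega_0-\omega_0')\int_{[0,\ep)^d}|\nabla Hl_e|^2.\]
On $\mathcal G_\ep$ the function $Hl_e-\ep v(\cdot/\ep)$ is $a_\ep$-harmonic and bounded by $\delta$. By \eqref{e.int} its energy on $S_0$ is $o(\ep^d)$. Letting $n\to\infty$, and using that $T_0$ changes sign when $\omega_0$ and $\omega_0'$ are exchanged,
\[\E[\omega_0\,e\cdot\xi_0e]=\E[(\omega_0-\omega_0')_+\,e\cdot T_0e]\ge\E\Big[(\omega_0-\omega_0')_+^2\int_{[0,1)^d}|\nabla v|^2\Big].\]
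Suppose that the right side is zero. Then almost surely $\nabla v=0$ on every cell where $\omega_z$ exceeds its essential infimum. So $\Delta v=0$ on $\R^d$, and $\nabla v\equiv e$ because $\phi$ is sublinear. This is a contradiction, and therefore $\xi_0\ne0$. \qed

\subsection{The variance bound is sharp}
We use the method of Chatterjee \cite{Ch}. Let $F=\lambda_k$, and take a checkerboard in which $\omega_0$ has a density with Lipschitz square root. The squared Hellinger distance between the laws of $\omega_0$ and $(1+s)\omega_0$ is $O(s^2)$. So for $s=c\ep^{d/2}$, multiplying the $O(\ep^{-d})$ relevant variables by $1+s$ changes their joint law by at most $\frac12$ in total variation. It also multiplies $M_\ep\ge c$ by $1+s$. Chebyshev's inequality then forces $\Var M_\ep\ge c\ep^d$.

\subsection{The linear rate is sharp}
Let $F=\lambda_1$, $\overline E\subset D$ and $a=I+\frac12\cos(2\pi x_2)\,e_1\otimes e_1$. Here $\phi=0$, $\bar a=I$, and $E$ is a ball. Extend $\psi$ to a smooth radial function which is negative outside $\overline E$. Let $\zeta\in C_c^\infty(-1,1)$ be a cutoff equal to $1$ on $[-\frac12,\frac12]$. For $0<s<\frac12$ set
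\[\varphi=s\ep\,\zeta(\psi/\ep)\cos(2\pi x_2/\ep),\qquad V=\{\psi+\varphi>0\}=\{\psi>-s\ep\cos(2\pi x_2/\ep)\}.\]
Call $\beta=\frac14\int_{\partial E}|\nabla\psi|n_1^2>0$, where $n$ is the unit normal. We use the coarea formula for $\psi$ and the equidistribution of $x_2/\ep$ modulo $1$ on spheres, after one integration by parts in $x_2$ for the integral over $E$. This gives $|V|=1+o(\ep)$ and
\[\int_Va_\ep\nabla\psi\cdot\nabla\psi=\lambda_0+\beta s\ep+o(\ep),\qquad\int_Va_\ep\nabla\psi\cdot\nabla\varphi=-\beta s\ep+o(\ep).\]
Also $\int_V|\nabla\varphi|^2\le Cs^2\ep$ and $\int_V(\psi+\varphi)^2=1+o(\ep)$. Hence
\[\lambda_1(V,a_\ep)\le\lambda_0-(\beta s-Cs^2)\ep+o(\ep).\]
Fixing $s$ small and applying Lemma \ref{l.shrink}, we get $M_\ep\le M_0-c\ep$ for all small $\ep$.

\end{document}
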